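\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\z}{\mathbf z}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\wc}{{*}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\CFK}{\widehat{CFK}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\zip}{zip}
\DeclareMathOperator{\unzip}{unzip}
\newcommand{\varbar}{\overline{\var}}

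\title{From sign variation to a knot Floer homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that knot Floer homology is computed by counting sign changes. A knot diagram with $c$ crossings determines a pointed CW complex with $3^c$ cells besides the basepoint, filtered by the sign variation of its Gauss word. We prove that the associated graded space has integral homology $\HFK$, and that over $\F_2$ and $\Q$ the filtered chain complex is homotopy equivalent to $\CFK$. We also prove that the filtered stable homotopy type is a knot invariant. The comparison with Floer theory uses a categorified $R$-matrix acting on ordinary tensor powers of the simplest hypertoric convolution algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generalities}

Let $K$ be an oriented knot in $S^3$, and let $\CFK(K)$ be the complex $\widehat{CF}(S^3)$ with the Alexander filtration of Ozsv\'ath--Szab\'o \cite{OS04} and Rasmussen \cite{Ras}. The homology of its associated graded complex is the knot Floer homology $\bigoplus_{m,a}\HFK_m(K,a)$. In this paper we describe these invariants in terms of sign variation, and we use the description to lift them to stable homotopy theory.

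Our starting point is a theorem of Lauda--Licata--Manion \cite{LLM}. They identify the algebras of bordered knot Floer homology \cite{OS18} with the hypertoric convolution algebras \cite{BLPW} of cyclic hyperplane arrangements. The idempotents become sign sequences with a prescribed number of sign changes, as in Karp--Williams' description of the $m=1$ amplituhedron \cite{KW}. The conjecture of \cite{LLM} on Fukaya categories of simple arrangements has since been proved by Lee--Li--Liu--Mak \cite{LLLM}.

These results concern the algebra attached to one horizontal slice of a knot. They leave open whether the knot invariant itself has a description in the same terms. We show that it does, and that the answer can be stated with no algebras at all.

\subsection{The sign variation of a knot diagram}\label{sec:intro-main}

For a real vector $z$, let $\var(z)$ be the number of sign changes in $z$ when its zeros are ignored. Let $\varbar(z)$ be the largest number of sign changes obtainable by replacing each zero by a sign.

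Draw $K$ as a long knot diagram $D$ that points upward at both ends, and in which both strands point upward at every crossing. Let $D$ have $c=c_++c_-$ crossings, of which $c_+$ are positive. Travel along $D$ carrying a sign, initially $+$. Reverse it whenever the tangent passes through the downward direction, and on each arrival at a positive crossing. Let $p_1,\dots,p_{2c}$ be the crossings in the order they are met, let $\epsilon_j$ be the sign carried through $p_j$, and let $\epsilon_\infty$ be the final sign. Given a number $y_p$ for each crossing $p$, put
\[
\z(y)=(1,\ \epsilon_1y_{p_1},\ \dots,\ \epsilon_{2c}y_{p_{2c}},\ \epsilon_\infty).
\]
A \emph{state} is an element $s\in\{1,-1,0\}^c$. Let $\z'(s)$ be $\z(s)$ with the zeros at positive crossings deleted, and define
\begin{equation}\label{eq:Aintro}
A(s)=\tfrac12\big(\varbar(\z'(s))-c\big).
\end{equation}
The states index the cells, other than the basepoint, of the one-point compactification
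\[
X(D)=\big([-1,1]^{c_-}\times\R^{c_+}\big)\cup\{\infty\}.
\]
Here $0$ denotes the interior of $[-1,1]$ at a negative crossing, and the origin of $\R$ at a positive crossing. The basepoint and the cells with $A(s)\le a$ form a subcomplex $X_a(D)$.

\begin{theorem}[cf.\ Section~\ref{sec:proof}]\label{thm:homology}
Let $D$ be any such diagram of $K$.
\begin{enumerate}
\item For all $m$ and $a$ we have $\widetilde H_{m+c_+}\big(X_a(D)/X_{a-1}(D);\Z\big)\cong\HFK_m(K,a;\Z)$.
\item Over $\F_2$ or $\Q$, the reduced cellular chain complex of $X(D)$, shifted down by $c_+$, is filtered chain homotopy equivalent to $\CFK(K)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[cf.\ Section~\ref{sec:invariance}]\label{thm:invariance}
Up to equivalence, the filtered finite spectrum $\X(K)=\Sigma^{-c_+}\Sigma^\infty X(D)$ depends only on $K$.
\end{theorem}

This invariant takes connected sums to smash products and mirror images to Spanier--Whitehead duals (Theorem~\ref{thm:properties}). The following consequences of Theorem~\ref{thm:homology} are immediate.

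\begin{corollary}\label{cor:intro}
\begin{enumerate}
\item The concordance invariant $\tau(K)$ of \cite{OS03} is the least $a$ for which the inclusion $X_a(D)\subset X(D)\simeq S^{c_+}$ is nonzero on reduced rational homology.
\item If all crossings of $D$ are positive, then knot Floer homology is a Borel--Moore homology group:
\[
\HFK_m(K,a)\cong H^{BM}_{m+c}\big(\{y\in\R^c:\var(\z(y))=c+2a\}\big).
\]
\end{enumerate}
\end{corollary}

Like the $m=1$ amplituhedron in \cite{KW}, the space in part (2) is a level set of sign variation on an affine subspace.

\subsection{Hypertoric algebras and a categorified $R$-matrix}

Let $B$ be the path algebra of the quiver $+\rightleftarrows-$. Then $B^{\otimes n}$ has one idempotent for each sign sequence of length $n$. It is presented by the relations A2 and A3 of \cite[Section 2.3]{LLM} for the $n$ coordinate hyperplanes in $\R^n$. By \cite[Sections 3.2 and 4.2]{LLM}, an Ozsv\'ath--Szab\'o algebra is obtained from this presentation by discarding the sequences with too few sign changes and killing those with too many.

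We keep all the sequences. To a crossing we attach a three-term complex $C_\pm$ of $B\otimes B$-bimodules. These complexes are inverse up to a shift and satisfy the braid relation (Proposition~\ref{prop:braid}). Thus a generator of the braid group acts on just two factors of an ordinary tensor product of algebras. By contrast, placing strands side by side in bordered Floer theory calls for the higher tensor product of Manion--Rouquier \cite{MR}. The chain complex of $X(D)$ is a partial trace of this action. We prove Theorem~\ref{thm:homology} by evaluating the same trace in a second way, which produces the twisted cube of resolutions of Ozsv\'ath--Szab\'o \cite{OS09}. Their theorem and the symmetry of the knot Floer complex are our only inputs from Floer theory.

\subsection{Combinatorial models and homotopy types}

Knot Floer homology has combinatorial descriptions by grid diagrams \cite{MOS}, by the cube of resolutions \cite{OS09,Gil}, and by tangle decompositions \cite{PV,OS18}. Sarkar studied spaces built from the poset of grid states \cite{Sar}. Manolescu--Sarkar \cite{MS} constructed a filtered spectrum from a grid diagram by means of framed flow categories, as Lipshitz--Sarkar had done for Khovanov homology \cite{LS}, and conjectured that it is a knot invariant. For algebraic links, Gorsky--N\'emethi \cite{GN} compute link Floer homology from a filtered cubical complex. Theorem~\ref{thm:homology} gives a description of a similar kind for all knots.

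Several ideas below come from elsewhere. Sign variation serves as a discrete winding number in the Conley index theory of braids of Ghrist--van den Berg--Vandervorst \cite{GVV}. Our singular crossing module is modelled on Soergel bimodules as they are used in \cite{Kho}. The reading of the parameter in \cite{OS09} as the parameter of a twisted trace is due to Beliakova--Putyra--Robert--Wagner \cite{BPRW}. The firing argument in Section~\ref{sec:firing} is standard in the theory of marked graphs \cite{CHEP}.

We do not prove that $\X(K)$ agrees with the spectrum of \cite{MS}, and we have no example of a nonzero Steenrod square $\mathrm{Sq}^2$. We also do not treat links or the doubly filtered complex $CFK^\infty$.

\subsection{Outline of paper}

Section~\ref{sec:words} sets up a calculus for sign variation, defines $X(D)$ and gives examples. Section~\ref{sec:invariance} proves Theorem~\ref{thm:invariance}. Section~\ref{sec:bimodules} introduces the crossing complexes and expresses them as mapping cones. Section~\ref{sec:HFK} proves Theorem~\ref{thm:homology}. Section~\ref{sec:properties} treats connected sums and mirror images.

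\section{Sign variation and knot diagrams}\label{sec:words}

\subsection{Words}

A \emph{word} is a finite sequence of letters $+$, $-$ and $\wc$. We call $\wc$ a \emph{wildcard} and write $\varnothing$ for the empty word. The symbols $\alpha,\beta,\epsilon$ denote signs. A bar exchanges $+$ and $-$, and fixes $\wc$ and $\varnothing$. Let $v(w)$ be the largest number of sign changes obtainable by replacing each wildcard of $w$, independently, by a sign. Then $v(w\epsilon w')=v(w\epsilon)+v(\epsilon w')$, and for a run of $i$ wildcards
\begin{equation}\label{eq:run}
v(\alpha\wc^i\beta)\in\{i,i+1\},\qquad v(\alpha\wc^i\beta)\text{ is even if and only if }\alpha=\beta.
\end{equation}
Let $[w]$ be the $2\times2$ matrix with entries $[w]_{\alpha\beta}=v(\alpha w\beta)$. Inequalities, maxima, minima and addition of a constant are understood entrywise.

\begin{lemma}\label{lem:words}
Let $w$ and $w'$ be words.
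\begin{enumerate}
\item $[ww']_{\alpha\beta}=\min_\epsilon\big([w]_{\alpha\epsilon}+[w']_{\epsilon\beta}\big)$. In particular $[ww']$ is a monotone function of $[w]$ and $[w']$.
\item $[ww']=\min_\epsilon[w\epsilon w']$ and $[w\wc w']=\max_\epsilon[w\epsilon w']$.
\item Reversing one of $\alpha,\beta$ changes $[w]_{\alpha\beta}$ by $\pm1$.
\item $[\wc\wc]=[\varnothing]+2$, \ $[\epsilon\epsilon]=[\epsilon]$, \ $[\epsilon\wc]=[\epsilon\bar\epsilon]=[\wc\bar\epsilon]$, \ and \ $[w\wc]_{\alpha\beta}=[w]_{\alpha\bar\beta}+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $v$ is additive under cutting at a sign, it suffices to prove (1) for $w=\wc^i$ and $w'=\wc^j$. By \eqref{eq:run}, both sums on the right are at least $i+j$ and have the parity of $[\wc^{i+j}]_{\alpha\beta}$. If $\epsilon$ is chosen with $[w]_{\alpha\epsilon}=i$, the sum is at most $i+j+1$. This proves (1) and the first half of (2). The second half of (2) is the definition of $v$. Parts (3) and (4) follow from \eqref{eq:run}.
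\end{proof}

By (4), a wildcard can be moved past any letter at the cost of barring that letter.

\subsection{The filtered space}

A long knot diagram is \emph{upright} if it points upward at its ends and along both strands of each crossing, and its curvature is nonzero wherever the tangent points straight down. We call the latter points \emph{downward points} and let $d$ be their number. Every diagram can be made upright by a planar isotopy.

Let $I=[-1,1]$, and let $I_+$ be $I$ with a disjoint basepoint. We name the cells $\{1\}$, $\{-1\}$, $(-1,1)$ of $I_+$ by $+$, $-$, $\wc$. Let $S^1=\R\cup\{\infty\}$, based at $\infty$. We name its cells $(0,\infty)$, $(-\infty,0)$, $\{0\}$ by $+$, $-$, $\varnothing$.

\begin{definition}\label{def:X}
For an upright diagram $D$, let $X(D)$ be the smash product of a copy of $I_+$ for each negative crossing and a copy of $S^1$ for each positive crossing. A state $s=(s_p)$ is a choice of a named cell in each factor. Its word $w(s)$ is obtained by travelling along $D$ and writing
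\begin{itemize}
\item $\wc$ at each downward point,
\item $s_p$ at each passage through a negative crossing $p$,
\item $\wc s_p$ at each passage through a positive crossing $p$.
\end{itemize}
We set
\[
A(s)=\tfrac12\big([w(s)]_{++}-\kappa\big),\qquad\kappa=d+c_-+3c_+.
\]
\end{definition}

The number $A(s)$ is an integer, since $d\equiv c\pmod 2$ by Whitney's formula. By Lemma~\ref{lem:words}(2), it does not increase on passing to a face, so $X_a(D)$ is a subcomplex. To recover \eqref{eq:Aintro}, use Lemma~\ref{lem:words}(4) to move the $d+2c_+$ wildcards that do not depend on $s$ to the right end of the word, and to remove them there.

\subsection{Examples}

\subsubsection{The left-handed trefoil}
Close the second strand of the braid $\sigma_1^{-3}$. Then $X(D)=I^3_+$ and
\[
\z(y)=(1,\,y_1,\,y_2,\,y_3,\,-y_1,\,-y_2,\,-y_3,\,-1).
\]
Apart from the basepoint, $X_{-1}$ is the vertex $(1,1,1)$, and $X_0$ is the hexagon of edges avoiding $\pm(1,-1,1)$. Next, $X_1$ is the disc formed by the three squares containing $(1,-1,1)$, and $X_2$ is the whole cube. The associated graded homology is therefore $\Z$ in the bidegrees $(m,a)=(0,-1)$, $(1,0)$ and $(2,1)$.

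\subsubsection{The figure-eight knot}
Close the last two strands of $(\sigma_1\sigma_2^{-1})^2$, so that the crossings $1$ and $3$ are positive. After reflecting the first two coordinates,
\[
\z(y)=(1,\,y_1,\,y_2,\,-y_4,\,y_1,\,y_3,\,y_4,\,y_2,\,y_3,\,1).
\]
The least value of $A$ is $-1$, and nine states attain it. The eight states with $s_2=+$, $s_4=\pm$ and $s_1,s_3\in\{+,\varnothing\}$ span an acyclic complex. The ninth is the $1$-cell $(\varnothing,+,\varnothing,\wc)$. Since $c_+=2$, the homology at this level is $\Z$ in Maslov degree $-1$.

\section{Invariance}\label{sec:invariance}

An \emph{equivalence} of filtered spaces or spectra is a zigzag of filtered maps that are homotopy equivalences on every filtration level. In this section we prove Theorem~\ref{thm:invariance}. It suffices to treat planar isotopies, all oriented Reidemeister moves of types I and II, and one move of type III \cite{Pol}.

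\subsection{Planar isotopies}

A planar isotopy between upright diagrams can be corrected near the crossings so that both strands point upward throughout, at the cost of finally turning each crossing through some number of full turns. During the corrected isotopy, the number of downward points on each edge is constant modulo $2$. Adding two downward points to an edge raises both $[w(s)]$ and $\kappa$ by $2$, so it leaves $A$ unchanged.

Modulo $2$, a full turn adds one downward point to each of the four half-edges at a crossing $p$. This raises $\kappa$ by $4$. Since $[\wc s_p\wc]=[\bar s_p]+2$, the reflection $y_p\mapsto-y_p$ identifies the two filtered spaces. We may therefore perform each Reidemeister move in a standard position.

\subsection{Labelled complexes}

\begin{definition}
A \emph{labelled complex} with $r$ strands is a finite pointed CW complex in which each cell other than the basepoint carries words $w_1,\dots,w_r$, such that the matrices $[w_i]$ do not increase on passing to a face. A pointed map of labelled complexes is \emph{decreasing} if it sends each point either to the basepoint or to a point whose matrices are no larger.
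\end{definition}

Suppose that a disc meets $D$ in $r$ arcs. Then $X(D)=Y\wedge Z$, where $Y$ comes from the crossings in the disc and is labelled by the words read along the arcs. For any labelled complex $Y'$ with $r$ strands, we filter $Y'\wedge Z$ by substituting its words for these $r$ subwords and evaluating $[\,\cdot\,]_{++}$. Fixing a cell of $Z$ and a filtration level singles out a subcomplex of $Y'$, which we call a \emph{slice}.

\begin{lemma}\label{lem:local}
A decreasing map $Y\to Y'$ that is a homotopy equivalence on every slice induces an equivalence $Y\wedge Z\to Y'\wedge Z$.
\end{lemma}

\begin{proof}
The induced map is filtered by Lemma~\ref{lem:words}(1). A filtration level of $Y\wedge Z$ is built by attaching $Y_\zeta\wedge D^k_+$ along $Y_\zeta\wedge S^{k-1}_+$ for each $k$-cell $\zeta$ of $Z$, where $Y_\zeta$ is the corresponding slice. The same holds for $Y'$. Apply the gluing lemma one cell at a time.
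\end{proof}

Below, $\ell\in\{+,-,\wc\}$ denotes the state of a negative crossing and $\ell'\in\{+,-,\varnothing\}$ that of a positive crossing.

\subsection{Reidemeister moves}

\subsubsection{Type I}
A kink on an upward strand has one downward point.

If the crossing is negative, then $\kappa$ increases by $2$, and $Y=I_+$ has the word $\ell\wc\ell$, with matrix $[\ell]+2$. By Lemma~\ref{lem:words}(2), a slice contains none of $I$, exactly one endpoint, or all of $I$. Collapse $I$ to a point labelled $\wc\wc$, whose matrix is $[\varnothing]+2$. This map is decreasing. By the same lemma, the point lies in a slice exactly when some endpoint of $I$ does. So Lemma~\ref{lem:local} applies.

If the crossing is positive, then $\kappa$ increases by $4$, and $Y=S^1$ has the word $\wc\ell'\wc\wc\ell'$, with matrix $[\wc\ell']+2$. Let $Y'$ be the circle with a single $1$-cell, labelled $\wc\wc\wc\wc$. The identity $Y'\to Y$ is decreasing. By Lemma~\ref{lem:words}(2), a slice of $Y$ is the basepoint, a closed half-circle, or all of $Y$. The corresponding slice of $Y'$ is the basepoint in the first two cases and $Y'$ in the third. So the kink suspends $X(D)$ once, which matches the increase in $c_+$.

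\subsubsection{Type II}\label{sec:R2}
The move creates one crossing of each sign, so $\kappa$ increases by $4$ and $Y=I_+\wedge S^1$. If the strands are parallel, we take both to point upward. Otherwise we take the first to point upward and the second to have one downward point, between the crossings. The pair of words is then one of
\[
(\ell\wc\ell',\ \ell\wc\ell'),\qquad(\ell\wc\ell',\ \wc\ell'\wc\ell),\qquad(\wc\ell'\ell,\ \wc\ell'\ell),\qquad(\wc\ell'\ell,\ \ell\wc\wc\ell').
\]
Move the wildcards separating $\ell$ from $\ell'$ past $\ell'$. In the first two cases this bars $\ell'$ in both words, which we undo by reflecting $S^1$. Now $\ell$ and $\ell'$ are adjacent in both words. By Lemma~\ref{lem:words}(4), the two cells $(\ell,\ell')$ in each of the pairs
\begin{equation}\label{eq:pairs}
\{(\wc,\epsilon),\ (\bar\epsilon,\epsilon)\},\qquad\{(\epsilon,\epsilon),\ (\epsilon,\varnothing)\}\qquad(\epsilon=\pm)
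\end{equation}
have the same matrices, so they lie in the same slices.

A pair of the first kind is a $2$-cell with a free edge. Removing both such pairs by elementary collapses leaves a circle. A pair of the second kind is an arc of this circle ending at the basepoint, and we collapse both arcs to the basepoint. Lemma~\ref{lem:local} applies to each step. There remains a circle with the single $1$-cell $(\wc,\varnothing)$, whose words are $(\wc\wc,\wc\wc)$ or $(\wc\wc,\wc\wc\wc)$. Each of their matrices exceeds by $2$ that of the picture without crossings. So the move suspends $X(D)$ once, as required.

\subsubsection{Type III}\label{sec:R3}
We use the move with three upward strands and three negative crossings. Both $Y$ and $Y'$ are $I^3_+$. A cell $\sigma=(\ell_1,\ell_2,\ell_3)$ has the words $\ell_i\ell_j$ in $Y$ and $\ell_j\ell_i$ in $Y'$, for $i<j$.

A two-letter word $w$ names a cell of $I^2$. Define a subcomplex $Q(w)\subset I^2$ by
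\[
Q(\epsilon\epsilon)=\{(\epsilon,\epsilon)\},\qquad
Q(\epsilon\wc)=Q(\epsilon\bar\epsilon)=Q(\wc\bar\epsilon)=(\{\epsilon\}\times I)\cup(I\times\{\bar\epsilon\}),\qquad
Q(\wc\wc)=I^2.
\]
The cell $w$ lies in $Q(w)$. If a cell $w'$ lies in $Q(w)$, then $Q(w')\subset Q(w)$, and $[w']\le[w]$ by Lemma~\ref{lem:words}. For a cell $\sigma$ of $Y$, put
\[
L(\sigma)=\{y:(y_i,y_j)\in Q(\ell_i\ell_j)\text{ for }i<j\}\subset Y,\qquad
L'(\sigma)=\{y:(y_j,y_i)\in Q(\ell_i\ell_j)\text{ for }i<j\}\subset Y'.
\]

\begin{lemma}
The complexes $L(\sigma)$ and $L'(\sigma)$ are contractible.
\end{lemma}

\begin{proof}
Write $y_i\succeq y_j$ for the condition ``$y_i=1$ or $y_j=-1$''. Each pair of coordinates is subject to a condition $y_i=y_j=\epsilon$, to a condition $\succeq$ in one direction, or to no condition. Passing from $L$ to $L'$ reverses each $\succeq$.

Suppose that some condition $y_i=y_j=\epsilon$ occurs. All conditions of this kind have the same $\epsilon$, since any two pairs share an index. Each of the other two conditions is then vacuous or says that the third coordinate equals $\epsilon$. So the complex is a point or an interval.

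Suppose that no such condition occurs. The only solutions of $y_1\succeq y_2\succeq y_3\succeq y_1$, or of the reversed cycle, are $\pm(1,1,1)$. The cell $\sigma$ lies in $L(\sigma)$ and is neither of these vertices. So the conditions defining $L(\sigma)$ do not form a cycle, and neither do those defining $L'(\sigma)$. Renumber so that every condition is $y_i\succeq y_j$ with $i<j$. Sliding first $y_1$, then $y_2$, then $y_3$ to $1$ is a contraction.
\end{proof}

By the carrier lemma there is a cellular map $f\colon Y\to Y'$ with $f(\sigma)\subset L'(\sigma)$ for every $\sigma$, and such a map is decreasing. Symmetrically we obtain $g\colon Y'\to Y$. Both $gf$ and the identity carry $\sigma$ into $L(\sigma)$, so they are joined by a cellular homotopy through decreasing maps. The same holds for $fg$. Hence $f$ is a homotopy equivalence on every slice. This completes the proof of Theorem~\ref{thm:invariance}.\qed

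\section{Bimodules for crossings}\label{sec:bimodules}

\subsection{Basic definitions}

A \emph{module with legs} $L$ is a graded $B^{\otimes L}$-module. Concretely, it is a graded module
\[
N=\bigoplus_{\alpha\in\{\pm\}^L}N_\alpha
\]
over $\Z[x_l:l\in L]$ in which $x_l$ has degree $1$ and reverses the sign $\alpha_l$. Our modules are bounded below and are free abelian of finite rank in each degree. We write $N\{k\}$ and $N[k]$ for upward shifts of the internal and homological degrees, and $\simeq$ for a zigzag of quasi-isomorphisms.

\begin{definition}
The \emph{join} of the legs $l,l'$ of $N$ is the complex
\[
\Cone\Big(N_{\alpha_l\ne\alpha_{l'}}\{1\}\xrightarrow{\ x_l-\lambda x_{l'}\ }N_{\alpha_l=\alpha_{l'}}\Big)
\]
of modules with legs $L\setminus\{l,l'\}$. The \emph{parameter} $\lambda$ is $1$ in this section. After an extension of scalars it may be any unit.
\end{definition}

Joins commute with one another and preserve quasi-isomorphisms, as do tensor products over $\Z$. Joining a leg $l$ of $N$ to a leg $l'$ of $N'$ in $N\otimes N'$ computes a derived tensor product over $B$. Suppose that $N'$ is free over $\Z[x_{l'}]$ on generators $g_i$ with signs $\epsilon_i$ at $l'$. Division by $x_l-\lambda x_{l'}$ shows that this join has homology only in degree zero, where it equals
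\begin{equation}\label{eq:free}
\bigoplus_iN_{\alpha_l=\epsilon_i}\otimes g_i .
\end{equation}
The same holds with $N$ and $N'$ exchanged, and for two pairs of legs at once.

For a word $w$, let $M_w$ be the module with one incoming and one outgoing leg given by
\[
(M_w)_{\alpha\beta}=x^{[w]_{\alpha\beta}}\,\Z[x^2],
\]
on which both variables act as multiplication by $x$. This is well defined by Lemma~\ref{lem:words}(3). The module $M_\varnothing$ is the diagonal bimodule $B$, and it is a unit for joining. Joining $M_\wc$ to a leg reverses the sign on that leg and shifts degrees by $\{1\}$.

\begin{lemma}\label{lem:concat}
Multiplication of polynomials is a quasi-isomorphism from the join of $M_w$ and $M_{w'}$ to $M_{ww'}$.
\end{lemma}

\begin{proof}
Fix $\beta$, and choose $\epsilon$ to minimize $k=[w']_{\epsilon\beta}$. By Lemma~\ref{lem:words}(3), $(M_{w'})_{+\beta}\oplus(M_{w'})_{-\beta}$ is free over $\Z[x]$ on one generator, of sign $\epsilon$ and degree $k$. By \eqref{eq:free}, the $(\alpha,\beta)$ part of the join has homology $(M_w)_{\alpha\epsilon}\{k\}$. Finally $[w]_{\alpha\epsilon}+k=[ww']_{\alpha\beta}$, by parts (1) and (3) of Lemma~\ref{lem:words}.
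\end{proof}

If $[w']\le[w]$, then $M_w\subset M_{w'}$. So a labelled complex $Y$ has a chain complex
\[
C(Y)=\bigoplus_\sigma M_{w_1(\sigma)}\otimes\dots\otimes M_{w_r(\sigma)}\,[\dim\sigma],
\]
whose differential is the cellular differential combined with these inclusions. For $X(D)$, labelled by the words $w(s)$, we write $C(D)$. The component $C(D)_{++}$ is the Rees complex of the filtration: its part of internal degree $2a+\kappa$ is $\widetilde C_*(X_a(D))$, and $x^2$ acts by the inclusions $X_a\subset X_{a+1}$.

\subsection{The crossing complexes}

At a crossing, let $x_1,x_2$ be the variables of the left and right incoming legs, and $y_1,y_2$ those of the left and right outgoing legs. The chain complexes of the two crossings, in homological degrees $1$ and $0$, are
\[
C_-=\big(M_\wc^{\otimes2}\to M_+^{\otimes2}\oplus M_-^{\otimes2}\big),\qquad
C_+=\big(M_{\wc+}^{\otimes2}\oplus M_{\wc-}^{\otimes2}\to M_\wc^{\otimes2}\big).
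\]
Their tensor factors run from $x_1$ to $y_2$ and from $x_2$ to $y_1$.

Let $E=M_\varnothing^{\otimes2}$ with factors running from $x_i$ to $y_i$. It has generators $e_{\alpha\beta}$ of degree zero, with incoming and outgoing signs $(\alpha,\beta)$, and relations
\begin{equation}\label{eq:E}
x_1e_{\alpha\beta}=y_1e_{\bar\alpha\beta},\qquad x_2e_{\alpha\beta}=y_2e_{\alpha\bar\beta}.
\end{equation}
Let $P$ be $E$ with its outgoing legs exchanged. Write $N\circ N'$ for the result of joining the outgoing legs of $N$ to the incoming legs of $N'$.

\begin{proposition}\label{prop:braid}
We have $C_-\circ C_+\simeq E\{4\}[1]\simeq C_+\circ C_-$, and $C_-$ satisfies the braid relation on three strands up to quasi-isomorphism.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:concat}, each composite is quasi-isomorphic to the chain complex of one of the labelled complexes of Section~\ref{sec:invariance}. In Section~\ref{sec:R2}, each pair \eqref{eq:pairs} contributes the cone of an isomorphism, and the remaining cell contributes $E\{4\}[1]$. The cellular maps and homotopies of Section~\ref{sec:R3} are decreasing, so they induce a chain homotopy equivalence.
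\end{proof}

\subsection{The singular crossing}

\begin{definition}
Let $S$ be the module with four legs generated in degree zero by $g_+$ and $g_-$, where all four signs of $g_\epsilon$ equal $\epsilon$, subject to
\begin{equation}\label{eq:S}
x_1x_2\,g_\epsilon=y_1y_2\,g_{\bar\epsilon},\qquad(x_1^2+x_2^2)\,g_\epsilon=(y_1^2+y_2^2)\,g_\epsilon .
\end{equation}
\end{definition}

The ring $\Z[x_1,x_2]$ is free over $\Z[x_1x_2,\,x_1^2+x_2^2]$ with basis $1,x_1,x_2,x_1^2$. Hence $S$ is free over $\Z[y_1,y_2]$ on the eight products of these monomials with $g_\pm$. Each of the eight has two equal outgoing signs.

The rule $g_\epsilon\mapsto e_{\epsilon\epsilon}$ defines maps $\unzip\colon S\to E$ and $\pi\colon S\to P$. Define $\zip\colon E\{2\}\to S$ by $e_{\alpha\beta}\mapsto\zeta_{\alpha\beta}$, where
\[
\zeta_{\epsilon\epsilon}=(x_1^2-y_2^2)\,g_\epsilon=(y_1^2-x_2^2)\,g_\epsilon,\qquad
\zeta_{\epsilon\bar\epsilon}=x_1y_1\,g_{\bar\epsilon}-x_2y_2\,g_\epsilon .
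\]
This respects \eqref{eq:E}, because the first relation in \eqref{eq:S} gives
\begin{align*}
x_1\zeta_{\epsilon\bar\epsilon}&=y_1(x_1^2-y_2^2)\,g_{\bar\epsilon},&
y_1\zeta_{\epsilon\bar\epsilon}&=x_1(y_1^2-x_2^2)\,g_{\bar\epsilon},\\
x_2\zeta_{\epsilon\bar\epsilon}&=y_2(y_1^2-x_2^2)\,g_\epsilon,&
y_2\zeta_{\epsilon\bar\epsilon}&=x_2(x_1^2-y_2^2)\,g_\epsilon .
\end{align*}

\begin{proposition}\label{prop:cones}
We have
\[
C_-\simeq\Cone\big(E\{2\}\xrightarrow{\zip}S\big),\qquad
C_+\simeq\Cone\big(S\xrightarrow{\unzip}E\big)\{2\}.
\]
\end{proposition}

\begin{proof}
The element $e_{\epsilon\epsilon}$ generates $M_\epsilon^{\otimes2}\subset P$, so the image of $\pi$ is $T=M_+^{\otimes2}+M_-^{\otimes2}$. These submodules are spanned by monomials and $M_+\cap M_-=M_\wc$, so their intersection is $M_\wc^{\otimes2}$. Therefore $C_-\simeq T$. The quotient $P/T$ is free abelian on $e_{+-}$ and $e_{-+}$.

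Evaluating on generators gives $\pi\circ\zip=0$ and $\unzip\circ\zip=x_1^2-x_2^2$. In particular $\zip$ is injective modulo every prime. The Hilbert series of $E\{2\}$, $S$ and $T$ are
\[
\frac{4\theta^2}{(1-\theta)^2},\qquad\frac{2(1+\theta)^2}{(1-\theta)^2},\qquad\frac4{(1-\theta)^2}-2,
\]
and the middle one is the sum of the other two. So the sequence
\begin{equation}\label{eq:ses}
0\to E\{2\}\xrightarrow{\zip}S\xrightarrow{\pi}T\to0
\end{equation}
is exact modulo every prime, and hence exact. This proves the first claim.

Let $G=\Cone(\unzip)$. No component of $P/T$ has two equal incoming signs, so $S\circ(P/T)$ is acyclic by \eqref{eq:free}. Hence $S\circ T\simeq S\circ P\simeq S$, where the last step uses the symmetry of \eqref{eq:S} in $y_1,y_2$. Under this identification, the map $S\circ T\to E\circ T\simeq T$ induced by $\unzip$ sends $g_\epsilon$ to $e_{\epsilon\epsilon}$, so it is $\pi$. By \eqref{eq:ses}, $G\circ C_-\simeq E\{2\}[1]$. Proposition~\ref{prop:braid} now gives
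\[
G\{4\}[1]\simeq G\circ C_-\circ C_+\simeq C_+\{2\}[1],
\]
which is the second claim.
\end{proof}

\section{Knot Floer homology}\label{sec:HFK}

By Theorem~\ref{thm:invariance}, it is enough to prove Theorem~\ref{thm:homology} for a \emph{braid diagram}. This is a diagram $D$ obtained from an upward braid with $n$ strands and $c\ge1$ crossings by closing the strands $2,\dots,n$ on the right. Each closing arc has one downward point, so $d=n-1$. Let $e_0,\dots,e_{2c}$ be the edges of $D$ in order. Let $\Bbbk$ be $\Z$, $\F_2$ or $\Q$, and put $\K=\Bbbk((q))$ and $t=q^2$. Then $\K$ is a principal ideal domain in which $t$ and all $1-t^i$ with $i>0$ are units.

\subsection{The twisted cube of resolutions}

A \emph{complete resolution} of $D$ replaces each crossing either by a four-valent vertex, or by its oriented smoothing with a bivalent vertex on each of the two arcs. Attaching the two ends of $D$ to an extra vertex $\star$ gives a directed graph $\Gamma$ with edges $e_0,\dots,e_{2c}$. For a vertex $p\neq\star$, let $|p|$ be half its valence. For a set $W$ of vertices with $\star\notin W$, put $|W|=\sum_{p\in W}|p|$. Let $\In(W)$ and $\Out(W)$ be the sets of edges entering $W$ from its complement and leaving $W$ for its complement.

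Let $\A(\Gamma)$ be the quotient of $\K[U_{e_0},\dots,U_{e_{2c}}]$ by the relations
\begin{align}
\sum_{e\text{ into }p}U_e&=t\sum_{e\text{ out of }p}U_e&&\text{for each four-valent vertex }p,\label{eq:linear}\\
\prod_{e\in\In(W)}U_e&=t^{|W|}\prod_{e\in\Out(W)}U_e&&\text{for each }W\text{ with }\star\notin W.\label{eq:nonlocal}
\end{align}
These algebras form a cube. At a positive crossing, the edge map is the quotient map from the singular to the smoothed resolution. At a negative crossing it goes the other way, and is multiplication by $tU_e-U_{e'}$, where $e$ is the left outgoing edge and $e'$ is the right incoming edge. Let $\mathcal C(D)$ be the total complex.

If $\Gamma$ smooths $i_+$ positive and $i_-$ negative crossings, then $\A(\Gamma)$ has homological degree $i_--i_+$. Its unit has Alexander degree $\frac12(c-n+1)-i_-$, and each $U_e$ has Alexander degree $-1$. Put $U=U_{e_0}$.

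\begin{theorem}[Ozsv\'ath--Szab\'o {\cite[Theorem 1.2]{OS09}}; see also \cite{Gil}]\label{thm:OS}
There are isomorphisms
\[
H_*(\mathcal C(D))\cong HFK^-(K;\Bbbk)\otimes_\Bbbk\K,\qquad H_*(\mathcal C(D)/U)\cong\HFK(K;\Bbbk)\otimes_\Bbbk\K
\]
of $\K[U]$-modules. They preserve the Alexander degree $a$, and the homological degree corresponds to $m-2a$, where $m$ is the Maslov degree.
\end{theorem}

The theorem is proved there over $\Z((t))$ and $\F_2((t))$. Our form follows by flat extension of scalars.

\subsection{Twisted traces}

From now on we extend all modules to $\K$. Place $C_\pm$ at each crossing of $D$ and $M_\wc$ at each downward point, and join legs along $D$. Use the parameter $q$ when $l$ is an outgoing leg of a crossing, and the parameter $1$ otherwise. Call the resulting complex, which has two legs, $J(D)$.

\begin{lemma}\label{lem:untwist}
There is a quasi-isomorphism $J(D)\to C(D)\otimes\K$. It commutes with the variable of the incoming leg, and with that of the outgoing leg up to a unit.
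\end{lemma}

\begin{proof}
Since $D$ is a single arc, the summand of $J(D)$ belonging to a state $s$ is the join of a linear chain $M_{w_1},\dots,M_{w_r}$ with $w_1\cdots w_r=w(s)$. Let $\lambda_j$ be the parameter between $M_{w_j}$ and $M_{w_{j+1}}$, and define units by $\rho_1=1$ and $\rho_j=\lambda_j\rho_{j+1}$. Rescaling $x$ by $\rho_j$ in the $j$th module turns every parameter into $1$. So the map
\[
f_1\otimes\dots\otimes f_r\longmapsto f_1(\rho_1x)\cdots f_r(\rho_rx)
\]
is a quasi-isomorphism to $M_{w(s)}\otimes\K$ by Lemma~\ref{lem:concat}. The $\rho_j$ do not depend on $s$, so these maps commute with the cellular differential.
\end{proof}

For a complete resolution $\Gamma$, define $J(\Gamma)$ in the same way, with $S$ at the four-valent vertices and $E$ at the smoothed crossings. By Proposition~\ref{prop:cones}, $J(D)$ is quasi-isomorphic to the total complex of a cube whose vertices are shifts of the $J(\Gamma)$ and whose edges are induced by $\zip$ and $\unzip$.

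Absorb each $M_\wc$ into the next incoming leg, by reversing the sign on that leg and shifting by $\{1\}$. Let $N$ be the tensor product of the resulting $c$ modules. Then $J(\Gamma)$ is a direct summand, selected by conditions on signs, of the Koszul complex of $N$ on the $2c-1$ forms $x_l-qx_{l'}$. Modulo these forms there is one variable $x_e$ for each edge $e$. It appears as $x_e$ on the incoming leg at the head of $e$, and as $qx_e$ on the outgoing leg at its tail. We put $U_e=x_e^2$.

\begin{lemma}\label{lem:regular}
The complex $J(\Gamma)$ has homology only in degree zero, and $U$ acts injectively on it.
\end{lemma}

\begin{proof}
We show that the Koszul complexes of $N$ on the $2c-1$ forms, with or without the extra element $U$, are exact in positive degrees. In each internal degree they are bounded complexes of finite free $\K$-modules. So we may replace $\K$ by the algebraic closure of a residue field. There $t$ is nonzero and is not a root of unity.

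The module $N$ is finite free over the polynomial ring in the $2c$ outgoing variables, so it is Cohen--Macaulay of dimension $2c$. It therefore suffices to show that our $2c$ elements have no common zero on the support of $N$ except the origin. On the support of $S$ or $E$, the multisets $\{x_1^2,x_2^2\}$ and $\{y_1^2,y_2^2\}$ agree. So at a common zero we can match each incoming edge $e$ at each crossing with an outgoing edge $e'$ such that $U_e=tU_{e'}$. This divides the edges into closed cycles and a path starting at $e_0$. On the path all $U_e$ vanish because $U=0$. On a cycle they vanish because $t$ is not a root of unity.
\end{proof}

\subsection{The trace of a complete resolution}\label{sec:firing}

\begin{proposition}\label{prop:resolution}
For each sign $\beta$ there is an isomorphism $\A(\Gamma)\cong H_0(J(\Gamma)_{+\beta})$ of modules over $\K[U_{e_0},\dots,U_{e_{2c}}]$. These isomorphisms identify the edge maps of $\mathcal C(D)$ with the maps induced by $\zip$ and $\unzip$. They identify the identity of $\A(\Gamma)$ with multiplication by $x_{e_{2c}}$ from $H_0(J(\Gamma)_{++})$ to $H_0(J(\Gamma)_{+-})$.
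\end{proposition}

\begin{proof}
\emph{Step 1: a presentation.}
Let $\delta_e$ be the number of downward points on $e$, increased by one for $e=e_{2c}$ if $\beta=-$. Close the first strand of the braid through $\star$, outside the other closing arcs. A simple directed cycle $\gamma$ of $\Gamma$ is then an embedded curve running monotonically around the braid axis, so it goes around exactly once. Writing $\delta(\gamma)=\sum_{e\in\gamma}\delta_e$, we obtain
\begin{equation}\label{eq:cycles}
\delta(\gamma)\in\{0,1\},\qquad\text{and}\qquad\delta(\gamma)=1\ \text{ if }\star\notin\gamma.
\end{equation}

The generators of $N$ are the elements $g_\sigma$, where $\sigma$ assigns a sign to each vertex and $\sigma(\star)=+$. Call a monomial $x^\mu g_\sigma$ \emph{admissible} if $\mu_e+\delta_e$ is odd exactly for those edges $e$ whose ends have different signs. This says that the signs agree at each join and equal $(+,\beta)$ at the two free legs. Let $\mathcal M$ be the free $\K$-module on the admissible monomials, modulo the monomial multiples of the \emph{firing relations}
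\[
\Big(\prod_{e\text{ into }p}x_e\Big)g_\sigma=q^{|p|}\Big(\prod_{e\text{ out of }p}x_e\Big)g_{\sigma'},
\]
where $p\ne\star$ and $\sigma'$ is $\sigma$ with the sign at $p$ reversed. By \eqref{eq:E} and \eqref{eq:S}, $H_0(J(\Gamma)_{+\beta})$ is the quotient of $\mathcal M$ by the relations \eqref{eq:linear}.

Let $g$ be the generator with all signs $+$, and let $\A'$ be the quotient of $\K[U_{e_0},\dots,U_{e_{2c}}]$ by \eqref{eq:nonlocal} alone. It suffices to show that
\[
\phi\colon\A'\to\mathcal M,\qquad U^\nu\mapsto x^{\delta+2\nu}g,
\]
is well defined and bijective.

\emph{Step 2: firing.}
A \emph{height} is an integer function $h$ on the vertices with $h(\star)=0$. Put $|h|=\sum_{p\ne\star}|p|h(p)$, and let $(\partial h)_e$ be the value of $h$ at the tail of $e$ minus its value at the head. We claim that for $x^\mu g_\sigma$ admissible,
\begin{equation}\label{eq:fire}
x^\mu g_\sigma=q^{|h|}\,x^{\mu+\partial h}\,g_{(-1)^h\sigma}\ \text{ in }\mathcal M\qquad\text{whenever }\mu+\partial h\ge0 .
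\end{equation}
We induct on $\sum_p|h(p)|$. If $h\neq0$, we may exchange the two sides so that $\max h>0$. Let $W$ be the set where the maximum is attained, so that $\star\notin W$. An edge of $\In(W)$ has $(\partial h)_e<0$, so $\mu_e\ge1$. A simple directed cycle inside $W$ has odd total $\mu$, by \eqref{eq:cycles} and admissibility. So the edges inside $W$ with $\mu_e=0$ form an acyclic graph. Hence some $p\in W$ has $\mu_e\ge1$ on all its incoming edges. Apply the firing relation at $p$ and lower $h(p)$ by one. This proves \eqref{eq:fire}.

Taking $h$ to be twice the indicator function of a set $W$ shows that $\phi$ respects \eqref{eq:nonlocal}. So $\phi$ is well defined. We also have
\begin{equation}\label{eq:fireU}
U^\nu=t^{|k|}\,U^{\nu+\partial k}\ \text{ in }\A'\qquad\text{whenever $k$ is a height and }\nu,\ \nu+\partial k\ge0 .
\end{equation}
This follows by the same induction, applying \eqref{eq:nonlocal} to the whole set $W$ on which $k$ is maximal.

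\emph{Step 3: the inverse.}
Let $x^\mu g_\sigma$ be admissible, and choose a height $h$ with $(-1)^h=\sigma$. Then $\mu+\partial h=\delta+2\nu$ for an integer vector $\nu$. On a simple directed cycle, $2\nu(\gamma)=\mu(\gamma)-\delta(\gamma)\ge-1$ by \eqref{eq:cycles}, so $\nu(\gamma)\ge0$. Therefore the minimum $k(p)$ of the sums of $\nu$ along directed paths ending at $p$ is finite, and $\nu+\partial k\ge0$. Replacing $h$ by $h+2(k-k(\star))$, we may assume that $\nu\ge0$. Define
\[
\psi(x^\mu g_\sigma)=q^{|h|}U^\nu\in\A'.
\]
Two choices of $h$ differ by twice a height, so $\psi$ is independent of the choice by \eqref{eq:fireU}. It respects the firing relation at $p$, since one may use heights on the two sides that differ by the indicator function of $p$. Taking $h=0$ gives $\psi\phi=1$, and \eqref{eq:fire} gives $\phi\psi=1$.

\emph{Step 4: the maps.}
All the maps in the statement are linear over the variables $U_e$, so it suffices to evaluate them on $x^\delta g$. The map $\unzip$ sends it to $x^\delta g$. The map $\zip$ multiplies it by $y_1^2-x_2^2=tU_e-U_{e'}$. Multiplication by $x_{e_{2c}}$ sends this generator for $\beta=+$ to the one for $\beta=-$.
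\end{proof}

\subsection{Proof of Theorem~\ref{thm:homology}}\label{sec:proof}

By Lemma~\ref{lem:regular}, the cube of the complexes $J(\Gamma)_{++}$ maps quasi-isomorphically onto the cube of their homology groups. Lemma~\ref{lem:untwist} and Propositions~\ref{prop:cones} and~\ref{prop:resolution} therefore give
\begin{equation}\label{eq:main}
C(D)_{++}[-c_+]\otimes\K\simeq\mathcal C(D)
\end{equation}
as complexes of $\K[U]$-modules, with $U$ acting as $x^2$ on the left. Including the shifts from the modules $M_\wc$ and from Proposition~\ref{prop:cones}, the generator $x^\delta g$ has internal degree $2(n-1)+2c_++2i_-$. This equals $2a+\kappa$ for $a=\frac12(n-1-c)+i_-$. So the filtration level $a$ on the left corresponds to the Alexander degree $-a$ on the right.

The variable $U$ acts injectively on both sides of \eqref{eq:main}. Taking its cone shows that their quotients by $U$ are also quasi-isomorphic. Theorem~\ref{thm:OS} now yields
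\begin{align*}
\widetilde H_{m+c_+}(X_a/X_{a-1};\Bbbk)\otimes\K&\cong\HFK_{m-2a}(K,-a;\Bbbk)\otimes\K,\\
\widetilde H_{m+c_+}(X_a;\Bbbk)\otimes\K&\cong HFK^-_{m-2a}(K,-a;\Bbbk)\otimes\K,
\end{align*}
and in the second line the inclusions $X_a\subset X_{a+1}$ correspond to $U$. The symmetry of the knot Floer complex under exchange of the two basepoints \cite[Section 3.5]{OS04} identifies
\[
\HFK_{m-2a}(K,-a)\cong\HFK_m(K,a),\qquad HFK^-_{m-2a}(K,-a)\cong H_m\big(F_a\CFK(K)\big),
\]
where $F_a$ is the Alexander filtration and $U$ again corresponds to the inclusions.

Distinct rational primes remain distinct primes in $\Z((q))$. So a finitely generated abelian group is determined by its tensor product with this ring, which proves (1). Over a field, a finite-dimensional filtered complex is a direct sum of filtered complexes of dimension one and two. It is therefore determined up to filtered homotopy equivalence by the bigraded module $\bigoplus_aH_*(F_a)$. The isomorphism type of this module can be read off after a field extension, which proves (2).\qed

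\section{Connected sums and mirror images}\label{sec:properties}

Let $X^-(D)$ be the space $X(D)$ filtered by $A^-(s)=\frac12([w(s)]_{+-}-1-\kappa)$. We have $A^-\le A$ by Lemma~\ref{lem:words}(3), so the identity $X(D)\to X^-(D)$ is filtered. On Rees complexes it is the map $x\colon C(D)_{++}\to C(D)_{+-}$.

\begin{lemma}\label{lem:end}
For a braid diagram $D$, this map is a quasi-isomorphism. Hence $X(D)\to X^-(D)$ induces an equivalence of filtered suspension spectra.
\end{lemma}

\begin{proof}
Over $\Z((q))$ the first claim follows from Lemmas~\ref{lem:untwist} and~\ref{lem:regular} and the last assertion of Proposition~\ref{prop:resolution}. This ring is faithfully flat over $\Z$. A homology isomorphism of finite spectra is an equivalence.
\end{proof}

\begin{theorem}\label{thm:properties}
Let $K$ and $K'$ be knots, and let $\overline K$ be the mirror image of $K$.
\begin{enumerate}
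\item The filtered spectra $\X(K\#K')$ and $\X(K)\wedge\X(K')$ are equivalent.
\item For $a<b$, the spectra $\X_b(K)/\X_a(K)$ and $\X_{-a-1}(\overline K)/\X_{-b-1}(\overline K)$ are Spanier--Whitehead dual.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $D$ and $D'$ be braid diagrams of $K$ and $K'$, and stack them to form $D\#D'$. The identity $X(D)\wedge X(D')\to X(D\#D')$ is filtered by Lemma~\ref{lem:words}(1). By Lemma~\ref{lem:end}, the natural map
\[
C(D)_{++}\otimes_{\Z[x^2]}\Z[x]\longrightarrow C(D)_{++}\oplus C(D)_{+-}
\]
of complexes with one leg is a quasi-isomorphism. Join it to $C(D')$ and apply \eqref{eq:free} and Lemma~\ref{lem:concat}. We find that $C(D)_{++}\otimes_{\Z[x^2]}C(D')_{++}\to C(D\#D')_{++}$ is a quasi-isomorphism. This is the map of Rees complexes induced by the identity, which proves (1).

For (2), let $\overline D$ be $D$ with every crossing changed. Index the states of both diagrams by $\{1,-1,0\}^c$, as in Section~\ref{sec:intro-main}. The vector that computes $A^-$ for $\overline D$ is $\z_{\overline D}(s)$ with its last entry negated. It is obtained from $\z_D(s)$ by negating every second entry, and the roles of deleted zeros and wildcards are exchanged.

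Suppose that two consecutive nonzero entries of $\z_D(s)$ are separated by $i$ wildcards and $j$ deleted zeros. By \eqref{eq:run}, this gap contributes $i$ or $i+1$ sign changes for $D$, and $j$ or $j+1$ for $\overline D$. By parity the two contributions add up to $i+j+1$. So the two variations add up to $2c+1$; this extends the duality between $\var$ and $\varbar$ used in \cite{KW,LLM}. It follows that $A^-_{\overline D}(s)=-A_D(s)$.

Define $I_+\wedge S^1\to(-1,1)\cup\{\infty\}$ by sending $(y,y')$ to $y'-y$ if $|y'-y|<1$, and to $\infty$ otherwise. The smash product of these maps over all crossings is a map $X(D)\wedge X^-(\overline D)\to S^c$. It sends the product of the cells $s$ and $s'$ to the basepoint unless $s'$ is a face of $s$ in $X(D)$, possibly $s$ itself. In that case $A_D(s)+A^-_{\overline D}(s')\ge0$. So it descends to a map
\[
\big(X_b(D)/X_a(D)\big)\wedge\big(X^-_{-a-1}(\overline D)/X^-_{-b-1}(\overline D)\big)\longrightarrow S^c .
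\]
The cells of both factors are indexed by the states with $a<A_D(s)\le b$. On cells of complementary dimension the map has degree $\pm1$ if $s=s'$, and is constant otherwise. It thus induces a perfect pairing of cellular chain complexes, so it is a duality map. Since $c_+(D)+c_+(\overline D)=c$, Lemma~\ref{lem:end} completes the proof.
\end{proof}

\end{document}
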